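\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\ds}{\mathfrak{s}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Spectral multiplicity in generic weight]{Spectral Multiplicity for Subgroups of the Modular Group in Generic Weight}
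\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the multiplicities in the spectrum of Maass waveforms of real weight $k$, with the multiplier system of $\eta^{2k}$, on every finite index subgroup of the modular group, for all $k$ outside a countable set. Leaving aside the eigenvalues of holomorphic type, every multiplicity is caused by a finite quotient of the modular group or by the reflection in the imaginary axis. In particular the spectrum of $\Gamma_0(N)$ is simple for every $N$. For $N=1$ this is the analogue of Cartier's conjecture.

For the modular group we also prove that, below any given bound, only finitely many weights $0<k<12$ have a multiple eigenvalue larger than $\frac14$. Finally, in generic weight the Laplace eigenvalue of a Maass waveform and the ratios of its Fourier coefficients of non-zero index are algebraically independent. The corresponding conjectures in weight zero remain open.
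\end{abstract}

\maketitle

\section{Introduction}

\subsection{Multiple eigenvalues and their causes}
Cartier \cite{Cartier} conjectured on numerical grounds that the cuspidal spectrum of the modular group $G=\mathrm{PSL}_2(\Z)$ is simple. The same was long expected of the new part of the spectrum of $\Gamma_0(N)$, until Str\"omberg \cite{St9} showed that two fifths of the new spectrum of $\Gamma_0(9)$ is multiple. He traced this to a subgroup $\Gamma^3$ of index three and to the reflection $z\mapsto-\bar z$. Humphries \cite{Humphries} then used twists to produce multiplicities for every level divisible by the square of an odd prime.

These are lower bounds. The question behind them is whether \emph{every} multiplicity has a cause of this kind, and on this very little is known. Even for $G$, the best upper bound for the multiplicity of an eigenvalue $\lambda$ is $O(\sqrt\lambda/\log\lambda)$, see \cite[\S4]{Sarnak}. A related belief, recorded in \cite{St9} and tested in \cite{BSV}, is that the eigenvalue and infinitely many Fourier coefficients of a Maass waveform not of CM-type are algebraically independent.

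\subsection{Varying the weight}
Weight zero belongs to a natural one-parameter family of spectral problems on the same surfaces. For $k\in\R$ let
\[
\Delta_k=-y^2\Bigl(\frac{\partial^2}{\partial x^2}+\frac{\partial^2}{\partial y^2}\Bigr)+iky\frac{\partial}{\partial x}.
\]
This operator describes a particle in a constant magnetic field. For a subgroup $\Gamma\subseteq G$ of finite index, let $\M_k(\Gamma,\lambda)$ be the space of square integrable solutions of $\Delta_kF=\lambda F$ which transform under $\Gamma$ like $y^{k/2}\eta(z)^{2k}$, where $\eta$ is Dedekind's function. Holomorphic and anti-holomorphic forms contribute eigenvalues of the shape
\begin{equation}\label{eq:holtype}
\bigl(\tfrac k2+n\bigr)\bigl(1-\tfrac k2-n\bigr),\qquad n\in\Z,
\end{equation}
which we say are of \emph{holomorphic type}. All other eigenvalues are called \emph{Maass eigenvalues}. They include every eigenvalue larger than $\frac14$.

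Bruggeman \cite{Br3,BrBook} showed that the eigenvalues of $G$ lie on analytic curves over $0<k<12$, and he studied the singular limit $k\to0$, in which a continuous spectrum appears. Str\"omberg \cite{StW} computed such curves and observed that they avoid crossing. Bruggeman, Fraczek and Mayer \cite{BFM} observed the same for a family of characters on $\Gamma_0(4)$, and described the curves which tend to the bottom of the continuous spectrum. Such a local analysis does not prove simplicity. It leaves room for further curves which end at cusp forms of the limit problem, and nothing useful is known about the multiplicities there.

Generic simplicity is classical for infinite-dimensional families of metrics \cite{Uhlenbeck}, and Hillairet and Judge \cite{HJ} proved it for certain degenerating families, such as Euclidean triangles. We know of no earlier result of this kind for $\Delta_k$ on $\Gamma\backslash\H$, even for $\Gamma=G$.

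\subsection{Formulation and discussion of the main theorem}
Throughout, a \emph{representation} is a finite-dimensional unitary representation $\rho\colon G\to\mathrm U(V)$ with finite image. Its kernel need not be a congruence subgroup. Let $\M_k(\rho,\lambda)$ be the corresponding space of vector-valued forms. Decomposing the permutation representation on $\Gamma\backslash G$ gives
\begin{equation}\label{eq:decomp}
\dim\M_k(\Gamma,\lambda)=\sum_{\rho\ \mathrm{irreducible}}n_\Gamma(\rho)\dim\M_k(\rho,\lambda),\qquad n_\Gamma(\rho)=\dim V^\Gamma .
\end{equation}
For $\gamma=\mat abcd$ put $\gamma^*=\mat dbca$ and $\rho^*(\gamma)=\rho(\gamma^*)^t$. Then $\rho^*$ is again a representation, and the reflection shows that it has the same spectrum as $\rho$. If $\rho$ is irreducible and $\rho^*=C\rho C^{-1}$, then $C^t=\pm C$ by Schur's lemma. We call $\rho$ \emph{orthogonal} or \emph{symplectic} according as the sign is $+$ or $-$, and \emph{complex} if $\rho^*\not\simeq\rho$. This is Dyson's threefold classification \cite{Dyson}. Put $\delta(\rho)=2$ if $\rho$ is symplectic and $\delta(\rho)=1$ otherwise.

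\begin{thm}\label{thm:main}
There is a countable set $E\subset\R$ with the following property. Let $k\notin E$, let $\rho$ and $\rho'$ be irreducible representations, and let $\lambda$ be a Maass eigenvalue of weight $k$ for $\rho$. Then
\begin{enumerate}[(a)]
\item $\dim\M_k(\rho,\lambda)=\delta(\rho)$;
\item $\M_k(\rho',\lambda)\neq0$ if and only if $\rho'\simeq\rho$ or $\rho'\simeq\rho^*$.
\end{enumerate}
Hence the multiplicity of $\lambda$ on any finite index subgroup $\Gamma$ is $n_\Gamma(\rho)$, $2n_\Gamma(\rho)$ or $n_\Gamma(\rho)+n_\Gamma(\rho^*)$, according as $\rho$ is orthogonal, symplectic or complex.
\end{thm}

The proof has two steps. The Fourier terms of a form have frequencies $\alpha+k/12$, and each of these vanishes at one \emph{singular} weight. We show that at such a weight an eigenvalue curve either has a transcendental singularity, or the Fourier term in question vanishes identically along the curve. In the second case the curve continues analytically and we follow it to the next singular weight. It cannot pass them all, for then the form would be zero. In this way no information about cusp forms of singular weight is needed.

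A multiplicity along a curve with a transcendental singularity forces an identity between meromorphic functions of two variables. In the second step we continue this identity to the region where Poincar\'e series converge. There it becomes a statement about matrix-valued Kloosterman sums, which we refute by means of the arithmetic of Dedekind sums.

The truncated Laplacian that we use is a variant of those of Lax--Phillips and Colin de Verdi\`ere \cite{CdV}. Its use for continuation in the weight and the eigenvalue simultaneously is due to Bruggeman, and our matrix $\Theta$ plays the role of the extended scattering matrix of \cite{BrBook,BFM}. The idea of following eigenvalue curves into a degeneration is also central to \cite{Wolpert,HJ,HJ2}.

\subsection{Applications}
For congruence subgroups the answer is particularly simple.

\begin{cor}\label{cor:cong}
Let $k\notin E$ and $N\ge1$. Every Maass eigenvalue of weight $k$ on $\Gamma_0(N)$ is simple. On $\Gamma(N)$, the eigenspace of every Maass eigenvalue is an irreducible representation of $G/\Gamma(N)$.
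\end{cor}

Applied with level $NN'$, this is a multiplicity one theorem which involves no Hecke operators: two forms of levels $N$ and $N'$ with the same Maass eigenvalue are proportional. For the modular group we can say more about the exceptions.

\begin{thm}\label{thm:finite}
\begin{enumerate}[(a)]
\item For every $X$ there are only finitely many pairs $(k,\lambda)$ with $0<k<12$, $\frac14<\lambda\le X$ and $\dim\M_k(G,\lambda)\geq2$.
\item No Maass cusp form of weight zero on $G$ belongs to a real-analytic family of square integrable forms of weights $k\in(-\varepsilon,\varepsilon)$.
\end{enumerate}
\end{thm}

By (a), all crossings in $(\frac14,X]$ are avoided once $k>0$ is small enough. Part (b) says that the weight destroys every cusp form, in the sense of Phillips and Sarnak \cite{PS}. It needs no hypothesis on multiplicities or on values of L-functions.

For $0<k<12$, a form in $\M_k(G,\frac14-\mu^2)$ has a Fourier expansion in Whittaker functions,
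\[
F(z)=\sum_{n\in\Z}a_nW_{\frac k2\sgn\nu_n,\mu}(4\pi|\nu_n|y)\,e(\nu_nx),\qquad \nu_n=n+\tfrac k{12},\quad e(x)=e^{2\pi ix}.
\]

\begin{thm}\label{thm:indep}
For all but countably many $k\in(0,12)$ the following holds for every non-zero form of weight $k$ on $G$ with a Maass eigenvalue $\lambda$. No coefficient $a_n$ vanishes, and the numbers $k$, $\lambda$ and $a_n/a_1$ $(n\in\Z$, $n\neq0,1)$ are algebraically independent over $\Q$.
\end{thm}

\subsection{Road map}
Section \ref{sec:back} collects standard facts on forms of real weight. Section \ref{sec:sing} contains the first step of the proof. In Section \ref{sec:main} we deduce the main theorem from a proposition on Kloosterman sums, which is proved in Section \ref{sec:kloost}. Theorems \ref{thm:finite} and \ref{thm:indep} are proved in Section \ref{sec:mod}, and Corollary \ref{cor:cong} in Section \ref{sec:rep}. The last section treats other Fuchsian groups and explains what remains open.

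\section{Background material}\label{sec:back}

From now on, ``for almost all $k$'' means for all but countably many $k$.

\subsection{Maass waveforms of real weight}
Let $T=\mat1101$ and $S=\mat0{-1}10$. Put $\phi_0=\operatorname{Im}\log\eta^2=\frac{\pi x}6+O(e^{-2\pi y})$ and
\[
j_k(\gamma,z)=\exp\bigl(ik(\phi_0(\gamma z)-\phi_0(z))\bigr).
\]
Then $j_k(T,z)=e(k/12)$. For $c>0$, Dedekind's transformation formula reads
\begin{equation}\label{eq:dedekind}
j_k(\gamma,z)=e^{ik\arg((cz+d)/i)}\,e\Bigl(k\,\frac{a+d}{12c}-k\,\ds(d,c)\Bigr),
\end{equation}
where $\ds(d,c)$ is the Dedekind sum. This rational number depends only on $d$ modulo $c$, and $\ds(d,c)=\ds(a,c)$ if $ad\equiv1\bmod c$. Rademacher's function, given for $c\neq0$ by $\Phi(\gamma)=\frac{a+d}c-12\sgn(c)\,\ds(d,|c|)$, satisfies
\begin{equation}\label{eq:rademacher}
\Phi(\gamma)\in\Z,\qquad|\Phi(\gamma_1\gamma_2)-\Phi(\gamma_1)-\Phi(\gamma_2)|\le3 .
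\end{equation}
For these facts see \cite{RG}.

The space $\M_k(\rho,\lambda)$ consists of the smooth functions $F\colon\H\to V$ such that
\begin{equation}\label{eq:aut}
F(\gamma z)=j_k(\gamma,z)\rho(\gamma)F(z)\quad(\gamma\in G),\qquad\Delta_kF=\lambda F,
\end{equation}
and $|F|$ is square integrable on $G\backslash\H$.

\begin{lemma}\label{lem:reflect}
We have $\dim\M_k(\rho,\lambda)=\dim\M_k(\rho^*,\lambda)$. If $\rho$ is symplectic, this dimension is even.
\end{lemma}
\begin{proof}
Put $F^\dagger(z)=\overline{F(-\bar z)}$. Conjugation by the reflection sends $\gamma$ to $(\gamma^*)^{-1}$, and $\phi_0(-\bar z)=-\phi_0(z)$. Hence $F\mapsto F^\dagger$ is an antilinear bijection from $\M_k(\rho,\lambda)$ to $\M_k(\rho^*,\lambda)$. If $\rho^*=C\rho C^{-1}$ with $C$ unitary and $C^t=-C$, then $F\mapsto C^{-1}F^\dagger$ is an antilinear map of $\M_k(\rho,\lambda)$ to itself with square $(\bar CC)^{-1}=-1$.
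\end{proof}

\subsection{Fourier expansions}
Let $V_\alpha$ be the eigenspace of $\rho(T)$ for the eigenvalue $e(\alpha)$, and let $P_\alpha$ be the orthogonal projection onto it. The set $\mathcal A=\{\alpha\in\Q: V_\alpha\ne0\}$ is a finite union of cosets of $\Z$. A solution of \eqref{eq:aut} has an expansion
\[
F(z)=\sum_{\alpha\in\mathcal A}F_\alpha(y)e(\nu_\alpha x),\qquad\nu_\alpha=\alpha+\tfrac k{12},\quad F_\alpha(y)\in V_\alpha,
\]
where
\begin{equation}\label{eq:ode}
-y^2F_\alpha''+R_\alpha F_\alpha=\lambda F_\alpha,\qquad R_\alpha(y)=\bigl(2\pi\nu_\alpha y-\tfrac k2\bigr)^2-\tfrac{k^2}4 .
\end{equation}
We call the weights $-12\alpha$, $\alpha\in\mathcal A$, \emph{singular}, and the components of their complement in $\R$ \emph{regular intervals}. If $\nu_\alpha\neq0$, every solution of \eqref{eq:ode} which does not grow exponentially is a multiple of
\[
w_\alpha(y)=W_{\frac k2\sgn\nu_\alpha,\mu}(4\pi|\nu_\alpha|y),\qquad\lambda=\tfrac14-\mu^2 .
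\]
The function $W_{\kappa,\mu}(z)$ is entire in $\kappa$ and $\mu^2$, and holomorphic for $z$ in the universal cover of $\C\setminus\{0\}$.

\begin{lemma}\label{lem:whit}
Let $r\ge1$ be an integer. If $W_{\kappa,\mu}(z)$ and $W_{\kappa,\mu}(e^{2\pi ir}z)$ are linearly dependent, then either one of $\frac12\pm\mu-\kappa$ is an integer, or $r>1$ and $2r\mu\in\Z$.
\end{lemma}
\begin{proof}
For $2\mu\notin\Z$ we have \cite[\S13.14]{DLMF}
\[
W_{\kappa,\mu}=\frac{\Gamma(-2\mu)}{\Gamma(\frac12-\mu-\kappa)}M_{\kappa,\mu}+\frac{\Gamma(2\mu)}{\Gamma(\frac12+\mu-\kappa)}M_{\kappa,-\mu}.
\]
The Wronskian of $M_{\kappa,\mu}$ and $M_{\kappa,-\mu}$ is $-2\mu$, and one turn around $0$ multiplies $M_{\kappa,\pm\mu}$ by $-e^{\pm2\pi i\mu}$. So the Wronskian of the two functions in the lemma is
\[
\pm\,\frac{\sin2\pi r\mu}{\sin2\pi\mu}\cdot\frac{2\pi i}{\Gamma(\frac12+\mu-\kappa)\Gamma(\frac12-\mu-\kappa)} .
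\]
By continuity this holds for all $\mu$.
\end{proof}

\subsection{Analytic dependence on the weight}\label{sub:analytic}
By subtracting a $G$-invariant function from $\phi_0$ we obtain a smooth real function $\phi$ on $\H$ with $\phi=\pi x/6$ for $y\geq\frac32$. We identify $F$ with $f=e^{-ik\phi}F$. Square integrable forms of all weights then lie in one Hilbert space $\mathcal H$, consisting of functions with $f(\gamma z)=\rho(\gamma)f(z)$. For $y\geq\frac32$ we have $f=\sum F_\alpha(y)e(\alpha x)$. The real $1$-form $A=d\phi-\frac{dx}{2y}$ is $G$-invariant, and $\Delta_k$ corresponds to the quadratic form
\[
\q_k(f)=\|df+ikAf\|^2-\tfrac{k^2}4\|f\|^2 .
\]
The region $y>2$ contributes $\sum_\alpha\q_{k,\alpha}(f)$ to it, where
\[
\q_{k,\alpha}(f)=\int_2^\infty\bigl(|F_\alpha'|^2+y^{-2}R_\alpha|F_\alpha|^2\bigr)\,dy .
\]
Let $\DD$ be the space of $f\in\mathcal H$ for which $df$ and $yf$ are square integrable on the standard fundamental domain. It embeds compactly in $\mathcal H$. On a regular interval we have $\nu_\alpha^2\gg1+\alpha^2$, locally uniformly in $k$, and
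\[
R_\alpha\geq2\pi^2\nu_\alpha^2y^2-\tfrac{k^2}2 .
\]
Therefore $\q_k$ is closed on $\DD$. As it is a polynomial in $k$, it defines a self-adjoint holomorphic family of type (B) with compact resolvent.

For such a family, the theorem of Kato and Rellich \cite[VII, Thm.~3.9 and Rem.~4.22]{Kato} provides a complete orthonormal system of eigenvectors which, like the eigenvalues, are real-analytic on the whole interval. We call the distinct eigenvalue functions $\lambda(k)$ \emph{branches}. The eigenvectors belonging to one branch span an analytic family of spaces $\VV(k)$ of constant finite dimension. There are countably many branches, so
\[
\VV(k)=\M_k(\rho,\lambda(k))\quad\text{for almost all }k.
\]
A \emph{Maass branch} is a branch which is not one of the functions \eqref{eq:holtype}. Its value is a Maass eigenvalue for almost all $k$. We will repeatedly use that two analytic functions on an interval which agree at uncountably many points are equal.

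\subsection{Poincar\'e series}
Let $k$ be non-singular and $\nu_\alpha>0$. Let $s>1+|k|$, $\lambda=s(1-s)$ and $m(y)=M_{\frac k2,s-\frac12}(4\pi\nu_\alpha y)$. The functions $m$ and $w_\alpha$ are independent solutions of \eqref{eq:ode}. For $v\in V_\alpha$ the series
\[
\mathcal P_v(z)=\sum_{\gamma\in\langle T\rangle\backslash G}j_k(\gamma,z)^{-1}\,m(\operatorname{Im}\gamma z)\,e(\nu_\alpha\operatorname{Re}\gamma z)\,\rho(\gamma)^{-1}v
\]
converges absolutely and satisfies \eqref{eq:aut}. Its Fourier expansion is classical, see \cite{Niebur}, \cite{Fay} and \cite[Ch.~9]{Hejhal}. After inserting \eqref{eq:dedekind}, the term of index $\beta$ is
\begin{equation}\label{eq:poincare}
\delta_{\alpha\beta}\,m(y)v+\frac{(2\pi)^{2s}\nu_\alpha^s|\nu_\beta|^{s-1}}{\Gamma(s+\frac k2\sgn\nu_\beta)}\,w_\beta(y)\,Z_{\alpha\beta}(s,k)v .
\end{equation}
Here
\begin{align*}
Z_{\alpha\beta}(s,k)&=\sum_{c\geq1}c^{-2s}\JJ_s\Bigl(\frac{4\pi^2\nu_\alpha\nu_\beta}{c^2}\Bigr)K_c(\alpha,\beta;k),\qquad
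\JJ_s(x)=\sum_{n\ge0}\frac{(-x)^n}{n!\,(2s)_n},\\
K_c(\alpha,\beta;k)&=\sum_{\substack{d\bmod c\\(d,c)=1}}e\Bigl(k\,\ds(d,c)+\frac{\alpha a+\beta d}c\Bigr)P_\beta\,\rho\mat abcd^{-1}P_\alpha ,
\end{align*}
and $(2s)_n$ is the rising factorial. Thus $\JJ_s$ is a normalized Bessel function: for $x>0$ we have $\Gamma(2s)J_{2s-1}(2\sqrt x)=x^{s-1/2}\JJ_s(x)$. The summands of the Kloosterman sum $K_c$ depend only on $d$ modulo $c$.

\section{Maass waveforms near a singular weight}\label{sec:sing}

Fix a representation $\rho$, possibly reducible, and a singular weight $k_0=-12\alpha$. Write $\nu=\nu_\alpha$ and $w=w_\alpha$. Let $J$ and $J'$ be the two regular intervals adjacent to $k_0$, in either order, and put $I=J\cup\{k_0\}\cup J'$.

\subsection{A truncated Laplacian}
Let $f^\sharp$ be obtained from $f$ by deleting the single term $F_\alpha(y)e(\alpha x)$ in the region $y>2$ of the fundamental domain. On $\DD^\sharp=\{f^\sharp:f\in\DD\}$ define
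\[
\q_k^\sharp(f^\sharp)=\q_k(f)-\q_{k,\alpha}(f),\qquad Bf^\sharp=F_\alpha(2)\in V_\alpha .
\]
Only the frequency $\nu_\alpha$ vanishes on $I$. So the argument of Section \ref{sub:analytic} shows that $\q_k^\sharp$ defines a self-adjoint family $L_k\geq-k^2/4$ of type (B), with compact resolvent, on \emph{all} of $I$. In particular its branches are analytic at $k_0$. We also regard $L_k$ as a map from $\DD^\sharp$ to its antidual.

\begin{lemma}\label{lem:trunc}
Let $k\in I$ and $\lambda\in\R$.
\begin{enumerate}[(a)]
\item The map $F\mapsto(f^\sharp,F_\alpha'(2))$ is a bijection from the solutions of \eqref{eq:aut} with $f^\sharp\in\DD^\sharp$ to the pairs $(g,p)\in\DD^\sharp\times V_\alpha$ with
\begin{equation}\label{eq:weak}
(L_k-\lambda)g=B^*p .
\end{equation}
\item As $(g,p)$ runs through these pairs, the rule $p+iBg\mapsto p-iBg$ defines a unitary operator $U(\lambda,k)$ on all of $V_\alpha$.
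\end{enumerate}
\end{lemma}
\begin{proof}
For (a), integration by parts gives \eqref{eq:weak}. Conversely, given $(g,p)$, extend the term of index $\alpha$ to $y>2$ as the solution of \eqref{eq:ode} with Cauchy data $(Bg,p)$. The result is a weak solution of \eqref{eq:aut}, hence a smooth one.

For (b), let $K=\ker(L_k-\lambda)$. Equation \eqref{eq:weak} is solvable exactly when $p\perp BK$, and then $Bg$ runs through a coset of $BK$. So the pairs $(Bg,p)$ form a space of dimension $\dim V_\alpha$. Moreover $\langle p,Bg\rangle=\q_k^\sharp(g)-\lambda\|g\|^2$ is real, whence $|p\pm iBg|^2=|p|^2+|Bg|^2$.
\end{proof}

Let $D$ be a small complex disc centred at $k_0$. On $\C\times D$ the operators $L_k-\lambda$ form a holomorphic Fredholm family, which is invertible for large negative $\lambda$. By the analytic Fredholm theorem,
\[
g(\lambda,k)=(L_k-\lambda)^{-1}B^*\qquad\text{and}\qquad\Theta(\lambda,k)=Bg(\lambda,k)\in\End(V_\alpha)
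\]
are meromorphic on $\C\times D$.

\subsection{The behaviour of a branch}

\begin{lemma}\label{lem:bounded}
No branch on $J$ tends to $+\infty$ as $k\to k_0$.
\end{lemma}
\begin{proof}
Suppose that $\lambda(k)\to\infty$, and let $f$ be an analytic unit eigenvector. Then $\lambda'=(\partial_k\q_k^\sharp)(f^\sharp)+(\partial_k\q_{k,\alpha})(f)$. Both $\q_k^\sharp(f^\sharp)$ and $\q_{k,\alpha}(f)$ are bounded below and their sum is $\lambda$, so both are $O(\lambda)$. Hence the first term of $\lambda'$ is $O(\lambda)$. For the second, note that
\[
\partial_kR_\alpha=\frac{yR_\alpha'(y)}{12\nu}-2\pi\nu y,\qquad|2\pi\nu y|\le R_\alpha+O(1).
\]
It follows that
\[
\lambda'=\frac1{12\nu}\int_2^\infty R_\alpha'\,|F_\alpha|^2\,\frac{dy}y+O(\lambda).
\]
By \eqref{eq:ode} the integrand equals $-H'(y)$, where
\[
H(y)=\frac1y\Bigl(\bigl|yF_\alpha'-\tfrac12F_\alpha\bigr|^2+\bigl(\lambda-\tfrac14-R_\alpha\bigr)|F_\alpha|^2\Bigr).
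\]
So the integral is $H(2)$, which is non-negative for $k$ near $k_0$. Thus $d\lambda/d|\nu|\geq-c\lambda$ for a constant $c$. Then $e^{c|\nu|}\lambda$ does not increase as $|\nu|$ decreases to $0$, a contradiction.
\end{proof}

\begin{defn}
A branch $\lambda$ on $J$ is \emph{transcendental at $k_0$} if, for every disc $D$ centred at $k_0$, the only holomorphic function on $\C\times D$ which vanishes at $(\lambda(k),k)$ for all $k\in J\cap D$ is zero.
\end{defn}

The next proposition is the key to the first step.

\begin{prop}\label{prop:dichotomy}
If a Maass branch on $J$ is not transcendental at $k_0$, then $F_\alpha=0$ for all $k\in J$ and all $F\in\VV(k)$.
\end{prop}
\begin{proof}
Let $\Psi\neq0$ be holomorphic on $\C\times D$ and vanish on the graph of $\lambda$. Dividing by a power of $k-k_0$, we may assume that $\Psi(\cdot,k_0)\neq0$. By Lemma \ref{lem:bounded} and the bound $\lambda\ge-k^2/4$, the graph has an accumulation point $(\lambda_0,k_0)$. The zeros of $\Psi(\cdot,k_0)$ are isolated and $\lambda$ is continuous, so $\lambda(k)\to\lambda_0$. By the Weierstrass preparation theorem, $\lambda$ is a convergent Puiseux series. That is, for some $r\geq1$, both $k$ and $\lambda$ are holomorphic functions near $0$ of the variable $\tau=|\nu|^{1/r}$. They are real for real $\tau$. If $\lambda$ is constant we take $r=1$.

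The maps $(g,p)\mapsto(L_k-\lambda)g-B^*p$ now form a holomorphic Fredholm family in the single variable $\tau$. So there are finitely many holomorphic solutions $(g_j(\tau),p_j(\tau))$ of \eqref{eq:weak} which span all solutions for small $\tau\neq0$. By Lemma \ref{lem:trunc}(b) and Cramer's rule, $U(\lambda,k)$ agrees for small real $\tau\neq0$ with a matrix $U(\tau)$ which is meromorphic at $0$. Being unitary for real $\tau$, it is holomorphic at $0$. For the same reason its eigenvalues are holomorphic at $0$, by Rellich's theorem for normal matrices \cite[II, Thm.~1.10]{Kato}.

Suppose that the conclusion fails. By analyticity, for almost all $k\in J$ there is then an $F\in\VV(k)$ with $F_\alpha=wv$ and $v\ne0$. This $v$ is an eigenvector of $U(\tau)$. Hence, for one of the holomorphic eigenvalues $\omega(\tau)$, the identity
\begin{equation}\label{eq:robin}
w'(2)-iw(2)=\omega(\tau)\bigl(w'(2)+iw(2)\bigr),\qquad w(y)=W_{\pm\frac k2,\mu}(4\pi\tau^ry),
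\end{equation}
holds for uncountably many $\tau>0$, and so identically.

Continue \eqref{eq:robin} once around $\tau=0$. The functions $k$, $\mu^2=\frac14-\lambda$ and $\omega$ return to their values, while the argument of $W$ is multiplied by $e^{2\pi ir}$. Thus $W_{\pm k/2,\mu}(z)$ and $W_{\pm k/2,\mu}(e^{2\pi ir}z)$ satisfy the same second order equation and the same non-trivial boundary condition, so they are linearly dependent. By Lemma \ref{lem:whit}, for every small $\tau>0$ either $\lambda(k)$ is of holomorphic type, or $r>1$ and $2r\mu\in\Z$. The first case occurs only countably often, because $\lambda$ is a Maass branch. So does the second, because $\lambda$ is not constant if $r>1$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:continue}
Let $\lambda$ be a Maass branch on a regular interval. Then $\lambda$ and $\VV$ continue analytically, across finitely many singular weights (possibly none), to a Maass branch and its family of eigenspaces on some regular interval, such that this branch is transcendental at an endpoint of that interval.
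\end{prop}
\begin{proof}
Suppose that the Maass branch $\lambda$ on $J$ is not transcendental at $k_0$. We show that it continues to $J'$. By Lemma \ref{lem:trunc}(a),
\[
\mathcal S(\lambda,k):=\ker(L_k-\lambda)\cap\ker B
\]
is the space of $F\in\M_k(\rho,\lambda)$ with $F_\alpha=0$. By Proposition \ref{prop:dichotomy} we have $\VV(k)=\mathcal S(\lambda(k),k)$ for almost all $k\in J$. In particular $\lambda$ is a branch of $L_k$, and so it extends analytically to $I$.

Let $g_1(k),\dots,g_n(k)$ be the analytic eigenvectors of $L_k$ for this branch. The Hermitian matrix $(\langle Bg_i,Bg_j\rangle)$ can be diagonalized analytically on $I$. The eigenvectors whose eigenvalue vanishes identically give an analytic family of spaces $\mathcal S(k)$, $k\in I$, which equals $\mathcal S(\lambda(k),k)$ for almost all $k$. So $\mathcal S=\VV$ on $J$, and $\lambda$ is a Maass branch on $J'$ too. Being analytic at $k_0$, it is not transcendental from that side either, and the same argument shows that its family of eigenspaces on $J'$ is $\mathcal S$.

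If the proposition were false, we could repeat this step indefinitely in both directions. We would get an analytic family of non-zero spaces $\VV(k)\subset\mathcal H$ for all $k\in\R$. For $\beta\in\mathcal A$, the map $f\mapsto F_\beta|_{y>2}$ is bounded and independent of $k$. It annihilates $\VV(k)$ for $k$ near $-12\beta$, and hence for all $k$. So every $F\in\VV(k)$ vanishes for $y>2$. Since $F$ is real-analytic, $F=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:trans}
Let $\lambda$ be a branch on $J$ which is transcendental at $k_0$.
\begin{enumerate}[(a)]
\item A non-zero meromorphic function on $\C\times D$ is holomorphic and non-zero at $(\lambda(k),k)$ for almost all $k\in J\cap D$.
\item For almost all $k\in J\cap D$, every $F\in\VV(k)$ satisfies $f^\sharp=g(\lambda(k),k)F_\alpha'(2)$, and $F\mapsto F_\alpha'(2)$ embeds $\VV(k)$ in an eigenspace of $\Theta(\lambda(k),k)$.
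\end{enumerate}
\end{lemma}
\begin{proof}
A non-zero meromorphic function on $\C\times D$ is a quotient $\Psi_1/\Psi_2$ of non-zero holomorphic functions. The restriction of $\Psi_1\Psi_2$ to the graph is analytic and not identically zero, which gives (a).

The function $\lambda$ is not a branch of $L_k$, since those are analytic at $k_0$. So $L_k-\lambda(k)$ is invertible for almost all $k$, and the formula for $f^\sharp$ follows from \eqref{eq:weak}. If $F\ne0$ then $f^\sharp\neq0$, so $p=F_\alpha'(2)\neq0$. Since $F_\alpha=wv$ for some $v$, we get $w'(2)\ne0$ and $\Theta p=F_\alpha(2)=\frac{w(2)}{w'(2)}\,p$.
\end{proof}

For the trivial representation $\dim V_\alpha=1$. So Proposition \ref{prop:continue} and Lemma \ref{lem:trans}(b) already show that, for almost all $k$, every Maass eigenvalue of $G$ is simple.

\section{The main theorem}\label{sec:main}

For general $\rho$ we must show that $\Theta$ has no unexpected multiple eigenvalues. Let $\mathcal Y_\alpha\subseteq\End(V_\alpha)$ be the linear span of the operators
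\[
P_\alpha\bigl(\rho(\gamma)+\rho(\gamma^*)\bigr)P_\alpha,\qquad\gamma\in G .
\]
The following proposition is proved in Section \ref{sec:kloost}.

\begin{prop}\label{prop:kloost}
Let $Q$ be a homogeneous polynomial on $\End(V_\alpha)$. If $Q(Z_{\alpha\alpha}(s,k))=0$ for all $k$ in an open interval and all large $s$, then $Q$ vanishes on $\mathcal Y_\alpha$.
\end{prop}

For the rest of this section let $\rho=\rho_1\oplus\rho_2$. Here $\rho_1$ is irreducible, and $\rho_2$ is either zero or an irreducible representation equivalent to neither $\rho_1$ nor $\rho_1^*$. Write $V_\alpha=V_{1,\alpha}\oplus V_{2,\alpha}$ accordingly.

\begin{lemma}\label{lem:algebra}
The space $\mathcal Y_\alpha$ contains an operator $Y_1\oplus Y_2$ such that $Y_1$ and $Y_2$ have no common eigenvalue and every eigenspace of $Y_1$ has dimension $\delta(\rho_1)$.
\end{lemma}
\begin{proof}
Extend $*$ linearly to $\C[G]$, so that $\rho_i(x^*)=\rho_i^*(x)^t$. The images of $x\in\C[G]$ in finitely many inequivalent irreducible representations can be prescribed independently. So if $\rho_i$ is complex, $\rho_i(x+x^*)$ can be any operator. If $\rho_i^*=C\rho_iC^{-1}$, then $\rho_i(x^*)$ is the adjoint of $\rho_i(x)$ for the symmetric or alternating bilinear form with matrix $C$, and $\rho_i(x+x^*)$ can be any operator which is self-adjoint for this form. The choices for $i=1$ and $i=2$ are independent.

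In the second case, $P_\alpha$ is self-adjoint for the form, because it is a polynomial in $\rho(T)$ and $T^*=T$. So $V_{i,\alpha}$ is non-degenerate, and it is an orthogonal sum of non-degenerate subspaces of dimension $\delta(\rho_i)$. An operator which acts by scalars on these subspaces, and by zero on $\ker P_\alpha$, is self-adjoint. In the complex case use any decomposition of $V_{i,\alpha}$ into lines. It remains to choose all the scalars distinct.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
All constructions in Sections \ref{sec:back} and \ref{sec:sing} respect the decomposition of $\rho$. Let $\lambda$ be a Maass branch for $\rho$, write $\VV(k)=\VV_1(k)\oplus\VV_2(k)$, and let $m_i=\dim\VV_i(k)$. We claim that
\begin{equation}\label{eq:claim}
m_1\geq1\quad\Longrightarrow\quad m_1\le\delta(\rho_1)\ \text{ and }\ m_2=0 .
\end{equation}
Analytic continuation preserves $m_1$ and $m_2$. By Proposition \ref{prop:continue} we may therefore assume that $\lambda$ is transcendental at an endpoint $k_0=-12\alpha$ of its interval $J$.

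Let $\mathcal X$ be the set of operators $X_1\oplus X_2$ on $V_{1,\alpha}\oplus V_{2,\alpha}$ for which some $\xi\in\C$ satisfies $\dim\ker(X_i-\xi)\geq m_i$ for $i=1,2$. This is a cone. It is Zariski closed, because the conditions on $(X_1,X_2,\xi)$ are closed and $\xi$ is a root of the monic characteristic polynomial of $X_1$. Let $Q$ be a homogeneous polynomial vanishing on $\mathcal X$. By Lemma \ref{lem:trans}(b), $Q(\Theta(\lambda(k),k))=0$ for almost all $k\in J\cap D$. By Lemma \ref{lem:trans}(a), $Q(\Theta)$ vanishes identically. Hence $\Theta(\lambda,k)\in\mathcal X$ at every point of $\C\times D$ where $L_k-\lambda$ is invertible.

Now take real $k>k_0$ in $D$ and $\lambda=s(1-s)$ with $s$ large, and put $Z=Z_{\alpha\alpha}(s,k)$. By \eqref{eq:poincare}, the term of index $\alpha$ in $\mathcal P_v$ is $(m+\theta wZ)v$ with a scalar $\theta\neq0$, and the remaining terms decay exponentially. Lemma \ref{lem:trunc}(a) gives
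\[
\Theta\,(m'+\theta w'Z)=m+\theta wZ,
\]
where $m,m',w,w'$ are evaluated at $y=2$. Since $mw'-m'w\neq0$, the operator $m'+\theta w'Z$ is injective, hence invertible. So $\Theta$ is obtained from $Z$ by a non-degenerate M\"obius transformation, and the two have the same eigenspaces. Thus $Z\in\mathcal X$. Proposition \ref{prop:kloost} now gives $\mathcal Y_\alpha\subseteq\mathcal X$, and Lemma \ref{lem:algebra} gives \eqref{eq:claim}.

Up to equivalence there are countably many pairs $(\rho_1,\rho_2)$. Let $E$ consist of their singular weights and the weights at which two distinct branches for one pair meet. For $k\notin E$, the eigenspace of any Maass eigenvalue is the space $\VV(k)$ of a Maass branch. The theorem follows from \eqref{eq:claim}, Lemma \ref{lem:reflect} and \eqref{eq:decomp}.
\end{proof}

\section{Kloosterman sums of varying weight}\label{sec:kloost}

We now prove Proposition \ref{prop:kloost}. Let $\mathcal R$ be the ring of finite linear combinations of the functions $k\mapsto e(\sigma k)$ with $\sigma\in\Q$. It is an integral domain, and we denote its field of fractions by $\mathcal K$. Write
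\begin{equation}\label{eq:Kc}
K_c=K_c(\alpha,\alpha;\cdot)=\sum_{d}e\bigl(k\,\ds(d,c)\bigr)X(\gamma),\qquad X(\gamma)=e\Bigl(\alpha\frac{a+d}c\Bigr)P_\alpha\rho(\gamma)^{-1}P_\alpha .
\end{equation}
This is a matrix over $\mathcal R$. We will show that $Q$ vanishes on the $\mathcal K$-span of the $K_c$, and that this span contains $\mathcal Y_\alpha$.

\subsection{Separating the moduli}
The next lemma is a weak relative of Siegel's theorem \cite{Siegel} on the algebraic independence of Bessel functions.

\begin{lemma}\label{lem:bessel}
The functions $(s,x)\mapsto\prod_i\JJ_s(x/c_i^2)$ on $(1,\infty)\times\R$, where $\{c_i\}$ runs through the finite multisets of positive integers, are linearly independent over $\C$.
\end{lemma}
\begin{proof}
For fixed $u>0$ the series for $\JJ_s(-4s^2u)$ has positive terms. By Stirling's formula, for bounded $t$ the logarithm of the term with $n=2st$ is
\[
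2s\bigl(t\log u-t\log t-(1+t)\log(1+t)+2t\bigr)+O(\log s).
\]
For large $t$ the terms decrease geometrically. Hence $\log\JJ_s(-4s^2u)=2s\,h(u)+O(\log s)$, where $h(u)$ is the maximum of the bracket. It is attained when $t(1+t)=u$, and so
\[
uh'(u)=t=\tfrac12\bigl(\sqrt{1+4u}-1\bigr).
\]
The analytic functions $h(u/c^2)$, $c\geq1$, are linearly independent, since their derivatives have the distinct branch points $-c^2/4$. Given finitely many multisets, we can therefore choose $u$ so that the sums $\sum_ih(u/c_i^2)$ are distinct. Along $x=-4s^2u$ the products then grow at distinct exponential rates.
\end{proof}

\begin{lemma}\label{lem:pencil}
Under the hypothesis of Proposition \ref{prop:kloost}, $Q$ vanishes on the $\mathcal K$-span of the matrices $K_c$, $c\geq1$.
\end{lemma}
\begin{proof}
Let $\ell$ be the degree of $Q$. With indeterminates $x_c$, write
\[
Q\Bigl(\sum_cx_cK_c\Bigr)=\sum_{\mathbf c}Q_{\mathbf c}\,x_{c_1}\cdots x_{c_\ell},
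\]
where $\mathbf c=\{c_1,\dots,c_\ell\}$ runs through multisets and $Q_{\mathbf c}\in\mathcal R$. We have to show that all $Q_{\mathbf c}$ are zero. Otherwise let $n_0$ be the least value of $c_1\cdots c_\ell$ with $Q_{\mathbf c}\neq0$, and put
\[
\Xi(s,k,x)=\sum_{c_1\cdots c_\ell=n_0}Q_{\mathbf c}(k)\prod_i\JJ_s(x/c_i^2).
\]
We have $Q_{\mathbf c}(k)\ll c_1\cdots c_\ell$ because $\|K_c\|\le c$, and $|\JJ_s(x)|\le e^{|x|}$. So the equation $Q(Z_{\alpha\alpha}(s,k))=0$ implies
\begin{equation}\label{eq:small}
\Xi(s,k,4\pi^2\nu_\alpha^2)\ll\Bigl(\frac{n_0}{n_0+1}\Bigr)^{2s}\qquad(s\to\infty)
\end{equation}
for each $k$ in the given interval.

The coefficient $\Xi_n(s,k)$ of $x^n$ in $\Xi$ is a rational function of $s$, of size $O(\ell^ns^{-n}/n!)$. Expanding these coefficients at $s=\infty$ gives an asymptotic expansion $\Xi\sim\sum_jr_j(k,x)s^{-j}$ with $r_j\in\mathcal R[x]$. By \eqref{eq:small}, $r_j(k,4\pi^2(\alpha+k/12)^2)$ vanishes on an interval, and hence for all real $k$. But $r_j$ is periodic in its first variable. So for each $k$ the polynomial $r_j(k,\cdot)$ has infinitely many roots, and $r_j=0$. Therefore every $\Xi_n$ has zero expansion at infinity, and $\Xi=0$. This contradicts Lemma \ref{lem:bessel}.
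\end{proof}

\subsection{Separating the terms of a Kloosterman sum}

\begin{lemma}\label{lem:dedekind}
Fix positive integers $g$ and $d$ with $(g,d)=1$, and a finite set $\Omega\subset\Q$. Let $c=gp$ with $p$ a sufficiently large prime. If $(d',c)=1$ and $\ds(d',c)-\ds(d,c)\in\Omega$, then $d'\equiv d^{\pm1}\bmod c$.
\end{lemma}
\begin{proof}
Let $a,a'\in[0,c)$ be the inverses of $d,d'$ modulo $c$. By \eqref{eq:rademacher}, $(a'+d'-a-d)/c$ lies in $12\Omega+\Z$. For large $p$ this gives $a'+d'\equiv a+d\bmod p$, so $d'\equiv d^{\pm1}\bmod p$. Interchanging $d'$ and $a'$ if necessary, we may assume that $d'=d+ip$ with $0\le i<g$. Write $i/g=u/v$ in lowest terms, so that $d'/c=u/v+d/c$. Choose matrices of determinant one
\[
\gamma_1=\begin{pmatrix}u&u'\\v&v'\end{pmatrix},\qquad\gamma_2=\begin{pmatrix}d'&*\\c&a'\end{pmatrix},
\]
with $\gamma_1$ depending only on $u/v$. Then
\[
\gamma_1^{-1}\gamma_2=\begin{pmatrix}c/v+v'd&*\\-vd&v(1-a'd)/c\end{pmatrix}.
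\]
The lower row is bounded as $p\to\infty$, so $\Phi(\gamma_1^{-1}\gamma_2)=-c/(v^2d)+O(1)$. Also $\Phi(\gamma_2)=-12\,\ds(d',c)+O(1)$. By \eqref{eq:rademacher},
\[
12\,\ds(d',c)=\frac c{v^2d}+O(1).
\]
The case $i=0$ gives $12\,\ds(d,c)=c/d+O(1)$. As $\Omega$ is bounded, we must have $v=1$ for large $p$, that is, $d'=d$.
\end{proof}

\begin{lemma}\label{lem:span}
The $\mathcal K$-span of the matrices $K_c$ contains $\mathcal Y_\alpha$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be a $\mathcal K$-linear functional on $\End(V_\alpha)\otimes\mathcal K$ which annihilates every $K_c$. Clearing denominators, we may write $\Lambda=\sum_{\sigma\in\Sigma}e(\sigma k)\Lambda_\sigma$, with $\Sigma\subset\Q$ finite and each $\Lambda_\sigma$ defined over $\C$. As $*$ commutes with inversion, it suffices to show that each $\Lambda_\sigma$ annihilates
\begin{equation}\label{eq:sym}
P_\alpha\bigl(\rho(\gamma)^{-1}+\rho(\gamma^*)^{-1}\bigr)P_\alpha
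\end{equation}
for every $\gamma=\mat abcd\in G$.

Let $n$ be the order of $\rho(T)$. The elements $\mat1n01$ and $\mat10n1$ lie in $\ker\rho$ and are fixed by $*$, so multiplying $\gamma$ by them on the right does not change \eqref{eq:sym}. Using the first, and the choice of sign, we arrange that $d>0$. Using the second, we can replace $c$ by any integer in the class $c\bmod nd$ without changing $d$. Put $g=(c,nd)$, which is prime to $d$. By Dirichlet's theorem we may assume that $c=gp$ with $p$ an arbitrarily large prime.

Consider the coefficient of $e\bigl((\sigma+\ds(d,c))k\bigr)$ in the identity $\Lambda(K_c)=0$. By Lemma \ref{lem:dedekind} with $\Omega=\Sigma-\Sigma$, only the residues $d$ and $a$ in \eqref{eq:Kc} contribute to it. They have the same Dedekind sum, and they correspond to $\gamma$ and $\gamma^*$. Hence
\[
\Lambda_\sigma\bigl(X(\gamma)+X(\gamma^*)\bigr)=0 .
\]
This holds also if $a\equiv d\bmod c$, since then $X(\gamma)=X(\gamma^*)$. Finally, $X(\gamma)+X(\gamma^*)$ is a non-zero multiple of \eqref{eq:sym}.
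\end{proof}

Lemmas \ref{lem:pencil} and \ref{lem:span} prove Proposition \ref{prop:kloost}, and this completes the proof of Theorem \ref{thm:main}.

\section{Maass waveforms on the modular group}\label{sec:mod}

In this section $\rho$ is trivial. Then $\mathcal A=\Z$, and $\dim\VV(k)=1$ for every Maass branch. At a singular weight $k_0=-12\alpha$ we regard $g(\lambda,k)$ as an element of $\DD^\sharp$. For $n\neq\alpha$, let $A_n(\lambda,k)$ be the value at $y=2$ of its Fourier term of index $n$, divided by $w_n(2)$. This function is meromorphic on $\C\times D$.

For real $k>k_0$ in $D$ and $\lambda=s(1-s)$ with $s$ large, the truncation of $\mathcal P_1$ is a multiple of $g(\lambda,k)$ by Lemma \ref{lem:trunc}(a). Since $K_1=1$, we have $Z_{\alpha n}(s,k)=1+O(1/s)$. So \eqref{eq:poincare} gives
\begin{equation}\label{eq:An}
A_n\bigl(s(1-s),k\bigr)=c(s,k)\,\frac{|\nu_n|^{s-1}}{\Gamma(s+\frac k2\sgn\nu_n)}\bigl(1+O_n(1/s)\bigr),
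\end{equation}
where $c(s,k)\neq0$ does not depend on $n$.

\begin{lemma}\label{lem:ends}
On a Maass branch for $G$ no Fourier coefficient vanishes identically. Every Maass branch is transcendental at both endpoints of its interval.
\end{lemma}
\begin{proof}
Continue the branch by Proposition \ref{prop:continue} to a weight $-12\alpha$ where it is transcendental. By Lemma \ref{lem:trans}(b), for almost all nearby $k$ a non-zero $F\in\VV(k)$ has $a_\alpha\neq0$, and its coefficients $a_n$, $n\ne\alpha$, are a common non-zero multiple of the $A_n(\lambda(k),k)$. By \eqref{eq:An} and Lemma \ref{lem:trans}(a), these are non-zero for almost all $k$. The first statement follows by analytic continuation, and the second then follows from Proposition \ref{prop:dichotomy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Cusp forms of weight zero on $G$ have $\lambda>\frac14$. So the eigenvalue of a family as in (b) would give a Maass branch which is analytic at $0$. This contradicts Lemma \ref{lem:ends}.

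For (a), let first $0<k\le6$, and use the operator $L_k$ with $\alpha=0$ and $I=(-12,12)$. If $\dim\M_k(G,\lambda)\geq2$, some non-zero form in this space has $a_0=0$. Hence $\ker(L_k-\lambda)\cap\ker B\neq0$.

On $[0,6]$ the branches of $L_k$ satisfy $|\lambda'|\ll1+|\lambda|$ uniformly, so only finitely many of them take a value in $(\frac14,X]$. Any two of these meet finitely often on $[0,6]$. Away from the intersections, $(k,\lambda)$ is a zero of the analytic function $\det(\langle Bg_i,Bg_j\rangle)$ attached to one of them, as in the proof of Proposition \ref{prop:continue}. If this function vanished identically, the branch would be a Maass branch on $(0,12)$ which is analytic at $0$, contradicting Lemma \ref{lem:ends}. So it has finitely many zeros on $[0,6]$. For $6\le k<12$ use $\alpha=-1$ instead.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:indep}]
Fix a Maass branch on $(0,12)$ and an analytic eigenvector, with Fourier coefficients $a_n(k)$. These are analytic, and by Lemma \ref{lem:ends} they are non-zero for almost all $k$. Let $Q$ be a non-zero polynomial over $\Q$ in $k$, $\lambda$ and finitely many variables $x_n$, $n\neq0$, which is homogeneous in the $x_n$. There are countably many branches and polynomials. So it suffices to show that $Q(k,\lambda(k),(a_n(k)))$ does not vanish identically.

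The branch is transcendental at $0$. By Lemma \ref{lem:trans} with $\alpha=0$, it is enough to show that the meromorphic function $Q(k,\lambda,(A_n(\lambda,k)))$ is not zero. Fix a small transcendental $k>0$, put $\lambda=s(1-s)$ and let $s\to\infty$. The numbers $|\nu_n|=|n+k/12|$ are multiplicatively independent, and $\Gamma(s+\frac k2)/\Gamma(s-\frac k2)\sim s^k$. So by \eqref{eq:An}, the quotient of two distinct monomials of the same degree in the $A_n$ grows or decays exponentially. The coefficients of the monomials which occur in $Q$ are non-zero polynomials in $s$. Hence one term dominates, and the sum is non-zero for large $s$.
\end{proof}

\section{Some consequences from representation theory}\label{sec:rep}

\subsection{Congruence subgroups}
Ng, Wang and Wilson \cite{NWW} proved that every finite-dimensional representation of $\mathrm{SL}_2(\Z)$ whose kernel is a congruence subgroup is equivalent to a unitary one with $\rho(S)$ symmetric and $\rho(T)$ diagonal. Since $S^*=S$ and $T^*=T$, such a $\rho$ satisfies $\rho^*=\rho$. So every irreducible congruence representation is orthogonal. Their examples show that this fails for some non-congruence representations.

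\begin{proof}[Proof of Corollary \ref{cor:cong}]
By Theorem \ref{thm:main}, a Maass eigenvalue $\lambda$ on $\Gamma(N)$ belongs to exactly one irreducible representation $\rho$ of $G/\Gamma(N)$, and its multiplicity on any $\Gamma\supseteq\Gamma(N)$ is $n_\Gamma(\rho)$. The components of a non-zero element of $\M_k(\rho,\lambda)$ span an irreducible submodule of $\M_k(\Gamma(N),\lambda)$ of dimension $\dim\rho$. This is therefore the whole space.

It remains to check that $n_{\Gamma_0(N)}(\rho)\le1$. Let $H$ be the upper triangular subgroup of $\mathrm{SL}_2(\Z/N\Z)$. By Gelfand's criterion it suffices to show that the anti-involution $*$ preserves every double coset $H\gamma H$. By the Chinese remainder theorem we may assume that $N$ is a prime power, so that $c$ or $a$ is a unit. If $c$ is a unit, both $\gamma$ and $\gamma^*$ lie in the double coset of $\mat0{-1/c}c0$. If $a$ is a unit, then $\gamma\in\mat10{c/a}1H$, and hence $\gamma^*\in H\mat10{c/a}1$.
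\end{proof}

\subsection{The multiplicities in weight zero}
\begin{example}\label{ex:gamma3}
The group $\Gamma^3$ is the kernel of the character $\chi$ of $G$ with $\chi(T)=e(1/3)$. Complex conjugation maps $\M_k(\chi,\lambda)$ onto $\M_{-k}(\bar\chi,\lambda)$. At $k=0$ the characters $\chi$ and $\bar\chi$ therefore have the same spectrum, and the map $F(z)\mapsto F(3z)$ carries these double eigenvalues to those found on $\Gamma_0(9)$ in \cite{St9}. On the other hand $\chi^*=\chi\not\simeq\bar\chi$, so for $k\notin E$ the two characters share no Maass eigenvalue. In particular, the exceptional set in Theorem \ref{thm:main} must contain $0$.
\end{example}

\section{Concluding remarks and possible extensions}

The arithmetic of $G$ enters only in the second step of the proof, and the first step applies to other groups. Let $\Gamma$ be any cofinite Fuchsian group with a single cusp, placed at $\infty$ with width one. Put $\vartheta=\operatorname{area}(\Gamma\backslash\H)/4\pi$. Choose a smooth invariant real $1$-form $A$ which equals $(2\pi\vartheta-\frac1{2y})\,dx$ high in the cusp. Then $dA+\frac{dx\wedge dy}{2y^2}$ has compact support on $\Gamma\backslash\H$, and its integral is zero by Stokes' theorem. After changing $A$ on a compact set we may therefore write $A+\frac{dx}{2y}=d\phi$ on $\H$. The functions $\exp(ik(\phi(\gamma z)-\phi(z)))$ are automorphy factors of weight $k$.

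\begin{thm}
For these automorphy factors and all but countably many $k$, every Maass eigenvalue of $\Delta_k$ on $\Gamma\backslash\H$ is simple.
\end{thm}
\begin{proof}
Sections \ref{sub:analytic} and \ref{sec:sing} use only that there is one cusp and that $\phi$ is a non-zero multiple of $x$ high in it. They apply to the trivial representation of $\Gamma$, with $k/12$ replaced by $\vartheta k$ and the height $2$ by a larger constant. Since $\dim V_\alpha=1$, Proposition \ref{prop:continue} and Lemma \ref{lem:trans}(b) give $\dim\VV(k)=1$ for every Maass branch.
\end{proof}

This includes all cofinite Hecke triangle groups.

Our results do not decide Cartier's conjecture, and they do not improve the bound for multiplicities in weight zero. Nor do they identify any particular weight as lying outside $E$. The method controls multiplicities which persist along a curve, and it gives no bound for the number of curves through a given point. It would be interesting to know whether the modular group has a multiple Maass eigenvalue in any irrational weight.

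\begin{thebibliography}{99}

\bibitem{BSV} A.~R. Booker, A. Str\"ombergsson and A. Venkatesh, \emph{Effective computation of Maass cusp forms}, Int. Math. Res. Not. (2006), Art. ID 71281.

\bibitem{Br3} R.~W. Bruggeman, \emph{Modular forms of varying weight. III}, J. Reine Angew. Math. \textbf{371} (1986), 144--190.

\bibitem{BrBook} R.~W. Bruggeman, \emph{Families of automorphic forms}, Monographs in Mathematics 88, Birkh\"auser, 1994.

\bibitem{BFM} R. Bruggeman, M. Fraczek and D. Mayer, \emph{Perturbation of zeros of the Selberg zeta-function for $\Gamma_0(4)$}, Exp. Math. \textbf{22} (2013), 217--242.

\bibitem{Cartier} P. Cartier, \emph{Some numerical computations relating to automorphic functions}, in: Computers in Number Theory, Academic Press, 1971, 37--48.

\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Pseudo-laplaciens. II}, Ann. Inst. Fourier \textbf{33} (1983), 87--113.

\bibitem{Dyson} F.~J. Dyson, \emph{The threefold way. Algebraic structure of symmetry groups and ensembles in quantum mechanics}, J. Math. Phys. \textbf{3} (1962), 1199--1215.

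\bibitem{Fay} J.~D. Fay, \emph{Fourier coefficients of the resolvent for a Fuchsian group}, J. Reine Angew. Math. \textbf{293/294} (1977), 143--203.

\bibitem{Hejhal} D.~A. Hejhal, \emph{The Selberg trace formula for $\mathrm{PSL}(2,\R)$, Vol.~2}, Lecture Notes in Math. 1001, Springer, 1983.

\bibitem{HJ} L. Hillairet and C. Judge, \emph{Spectral simplicity and asymptotic separation of variables}, Comm. Math. Phys. \textbf{302} (2011), 291--344.

\bibitem{HJ2} L. Hillairet and C. Judge, \emph{Hyperbolic triangles without embedded eigenvalues}, Ann. of Math. (2) \textbf{187} (2018), 301--377.

\bibitem{Humphries} P. Humphries, \emph{Spectral multiplicity for Maa\ss{} newforms of non-squarefree level}, Int. Math. Res. Not. (2019), no.~18, 5703--5743.

\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{NWW} S.-H. Ng, Y. Wang and S. Wilson, \emph{On symmetric representations of $\mathrm{SL}_2(\Z)$}, Proc. Amer. Math. Soc. \textbf{151} (2023), 1415--1431; arXiv:2203.15701.

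\bibitem{Niebur} D. Niebur, \emph{A class of nonanalytic automorphic functions}, Nagoya Math. J. \textbf{52} (1973), 133--145.

\bibitem{DLMF} F.~W.~J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

\bibitem{PS} R.~S. Phillips and P. Sarnak, \emph{On cusp forms for co-finite subgroups of $\mathrm{PSL}(2,\R)$}, Invent. Math. \textbf{80} (1985), 339--364.

\bibitem{RG} H. Rademacher and E. Grosswald, \emph{Dedekind sums}, Carus Mathematical Monographs 16, Mathematical Association of America, 1972.

\bibitem{Sarnak} P. Sarnak, \emph{Spectra of hyperbolic surfaces}, Bull. Amer. Math. Soc. \textbf{40} (2003), 441--478.

\bibitem{Siegel} C.~L. Siegel, \emph{\"Uber einige Anwendungen diophantischer Approximationen}, Abh. Preu\ss. Akad. Wiss., Phys.-Math. Kl. (1929), no.~1.

\bibitem{StW} F. Str\"omberg, \emph{Computation of Maass waveforms with nontrivial multiplier systems}, Math. Comp. \textbf{77} (2008), 2375--2416.

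\bibitem{St9} F. Str\"omberg, \emph{Newforms and spectral multiplicity for $\Gamma_0(9)$}, Proc. London Math. Soc. (3) \textbf{105} (2012), 281--310.

\bibitem{Uhlenbeck} K. Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. \textbf{98} (1976), 1059--1078.

\bibitem{Wolpert} S.~A. Wolpert, \emph{Disappearance of cusp forms in special families}, Ann. of Math. (2) \textbf{139} (1994), 239--291.

\end{thebibliography}

\end{document}
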